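# Sharp stability for Alexandrov's theorem with bubbling, and convergence of volume-preserving mean curvature flow in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E\subset\mathbb R^{n+1}$, $n\ge2$, have given volume and bounded perimeter, and let its mean curvature be $\varepsilon$-close to a constant in $L^1$. We prove that $E$ is $O(\varepsilon)$-close in volume to a union of equal balls, and we find the optimal rate for the perimeter. If the deficit is also small in $L^n$, we find the optimal rate in Hausdorff distance. We deduce that every volume-preserving flat flow converges to a fixed union of equal balls, with an explicit rate, even when the balls touch.

## 1. Introduction

Throughout, $n\ge2$, sets lie in $\mathbb R^{n+1}$, $P$ is the perimeter, and $H$ is the sum of the principal curvatures.

We consider two linked questions. How close is a set of almost constant mean curvature to a union of equal balls? Does every weak solution of volume-preserving mean curvature flow converge to such a union? The flow controls $H-\lambda$, for a constant $\lambda$, only in $L^2$. For $n\ge3$ this is weaker than the scale-invariant norm $L^n$.

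### Previous results

- Ciraolo–Maggi [3] quantified bubbling for an $L^\infty$ deficit. An $L^2$ deficit was treated in [5], assuming a positive lower bound on $H$. Poggesi [16] treated an $L^1$-type deficit, with constants depending on further geometric bounds.
- With only volume and perimeter bounds, the best result is that of Julin–Niinikoski [10]. It needs smallness in $L^n$ and has a non-sharp exponent. Jia–Zhang [7] extended it to capillary hypersurfaces, with exponent $(n+2)^{-2}$, and raised the question of convergence of the associated flat flows.
- Julin–Morini–Oronzio–Spadaro [8] proved $P(E)-P(B_1)\le C\|H-\bar H\|_{L^2}^2$ in $\mathbb R^3$ when $|E|=|B_1|$, below the perimeter of two bubbles. Figalli–Zhang [6] proved it in all dimensions for sets assumed to have small excess with respect to one ball.
- Flat flows converge exponentially in the plane [9]. In $\mathbb R^3$ they approach unions of balls with possibly moving centres [10], and they converge if these balls stay uniformly separated [8]. In higher dimensions, convergence from general data was known for the discrete scheme with a fixed time step [14].

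### New results

A set $E$ of finite perimeter is *regular* in an open set $O$ if every point of $O$ has a neighbourhood $U$ and a constant $K$ such that
$$P(E)\le P(G)+K|E\Delta G|\quad\text{whenever }E\Delta G\Subset U.$$
It is *admissible* if it is bounded and regular in $\mathbb R^{n+1}$. Every bounded $C^{1,1}$ open set is admissible. The condition is only qualitative: no estimate below depends on $K$.

Put
$$h(t)=\begin{cases}t\log(e+1/t),&n=2,\\ t^{1/(n-1)},&n\ge3,\end{cases}\qquad \omega(t)=t\,h(t).$$

**Theorem A.** Given $n$ and $v,P_0>0$, there are $\varepsilon_0,C>0$ with the following property. Let $E$ be admissible, with $|E|=v$ and $P(E)\le P_0$. Let $\lambda\in\mathbb R$ and suppose
$$\varepsilon:=\|H-\lambda\|_{L^1(\partial E)}\le\varepsilon_0 .$$
Then there are $N\geq1$ balls $B_r(x_i)$, with $N|B_r|=v$ and $|x_i-x_j|\ge 2r-Ch(\varepsilon)$ for $i\neq j$, such that:

(a) $\|\chi_E-\sum_i\chi_{B_r(x_i)}\|_{L^1}+|\lambda-n/r|\le C\varepsilon$.

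(b) $|P(E)-NP(B_r)|\le C\omega(\varepsilon)$.

(c) If also $\|H-\lambda\|_{L^n}\le\varepsilon_0$, the Hausdorff distance between $\partial E$ and $\bigcup_i\partial B_r(x_i)$ is at most $Ch(\varepsilon)$.

(d) If $|x_i-x_j|\ge 2r+\kappa$ for all $i\ne j$, where $\kappa>0$, then
$$|P(E)-NP(B_r)|\le C(n,v,P_0,\kappa)\,\|H-\lambda\|_{L^2}^2 .$$

The rates in (a), (b) and (c) are optimal, even if the deficit is measured in $L^\infty$ (Section 6). Parts (b) and (d) give the inequality of [8] in every dimension.

We use the flat flows of Mugnai–Seis–Spadaro [15]. Let $E_0$ be a bounded set of finite perimeter and volume $v>0$. For a time step $\tau$, let $E_j^\tau$ minimize
$$P(F)+\frac1\tau\int_F\operatorname{sd}_{E^\tau_{j-1}}+\frac1{\sqrt\tau}\big||F|-v\big|,$$
where $E_0^\tau=E_0$ and $\operatorname{sd}$ is the signed distance. A *flat flow* is a family $E(t)$ such that $E^\tau_{\lfloor t/\tau\rfloor}\to E(t)$ in $L^1$ for every $t$, along a sequence $\tau\to0$.

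**Theorem B.** For every flat flow there is a finite union $E_\infty$ of disjoint open balls of equal radius such that $P(E(t))\to P(E_\infty)$ and, for $t\ge1$,
$$|E(t)\Delta E_\infty|\le\begin{cases}Ce^{-c\sqrt t},&n=2,\\ Ct^{-1/(n-2)},&n\ge3.\end{cases}$$
If the balls have disjoint closures, then $|E(t)\Delta E_\infty|\le Ce^{-ct}$. The constants depend on the flow.

By reflection, Theorem A also gives the sharp form of the stability estimate of [7] for contact angle $\pi/2$. We do not treat other angles, and we do not claim that the rates in Theorem B are optimal.

The main tool is an obstacle problem posed inside $E$. It isolates a single sheet of $\partial E$ even when another sheet is arbitrarily close. We use it first to exclude hidden boundaries in the limit. We then use it to split $E$ into single bubbles, replacing each neck by a curvature error of known sign. Minkowski's identity bounds these errors linearly.

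## 2. Preliminary lemmas

Write $B=B_1(0)$, $\mu_E=\mathcal H^n\llcorner\partial^*E$, and $\nu$ for the outer normal. Tangential operators carry a superscript $T$. Until Section 6 we normalize $\lambda=n$ and put
$$J(E)=P(E)-n|E|,\qquad \varepsilon_p=\|H-n\|_{L^p(\mu_E)}.$$
Note that $J(B)=|B|$. For $t\le1$ we have $t^{2/n}\le h(t)$ and $t^{n/(n-1)}\le\omega(t)\le h(t)^n$.

We use the following standard facts [11, 17]. Where $E$ is regular, we take its open representative. Then $\partial^*E$ is locally a $C^{1,\alpha}\cap W^{2,2}$ graph, $\mathcal H^n(\partial E\setminus\partial^*E)=0$, and $H$ is locally bounded. For admissible $E$ and Lipschitz $X$ and $u$, we have the first variation formula and the Michael–Simon inequality:
$$\int\operatorname{div}^TX\,d\mu_E=\int HX\cdot\nu\,d\mu_E,\qquad 
\|u\|_{L^{n/(n-1)}(\mu_E)}\le C\int(|\nabla^Tu|+|Hu|)\,d\mu_E .$$
We also use Allard's integral compactness theorem and his regularity theorem [1].

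**Lemma 1 (obstacle problem).** Let $E$ be admissible and $\Lambda>0$. Suppose $F\subset E$ minimizes $P-\Lambda|\cdot|$ among subsets of $E$ that differ from $F$ in a compact subset of $O$. Then $F$ is regular in $O$. Almost everywhere in $O$, we have $H_F=\Lambda$ on $\partial F\cap E$, while $\nu_F=\nu_E$ and $H_F=H_E$ on $\partial F\cap\partial E$.

*Proof.* If $G\Delta F$ lies in a small ball in $O$, submodularity of the perimeter gives
$$\begin{aligned}P(F)&\le P(G\cap E)+\Lambda|F\Delta G|\\&\le P(G)+P(E)-P(G\cup E)+\Lambda|F\Delta G|\le P(G)+(K+\Lambda)|F\Delta G|.\end{aligned}$$
Inside $E$ all variations are allowed, so $H_F=\Lambda$ there. Two $W^{2,2}$ functions have the same first and second derivatives almost everywhere on their coincidence set. ∎

Write $x=(y,z)\in\mathbb R^n\times\mathbb R$ and $\nu=(\nu',\nu_z)$. Let $D_\rho\subset\mathbb R^n$ be the disc of radius $\rho$, and $K_\rho=D_{2\rho}\times(-2\rho,2\rho)$. The *fibre* over $y$ is $\{y\}\times(-2\rho,2\rho)$. Fix a standard radial mollifier $\phi_r$, compactly supported in $D_r$, with $\phi_r\ge cr^{-n}$ on $D_{r/2}$.

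The next lemma is in the spirit of the approximation theorems of Almgren, Brakke and Menne; see [13].

**Lemma 2 (counting sheets).** For each integer $Q\ge1$ there are $\eta\in(0,\frac12)$ and $C$, depending on $n,Q$, with the following property. Let $\rho\le\eta$ and let $E$ be regular in $K=K_\rho$. Call a point of $\partial^*E\cap K$ *good* if $|z|<\rho$ and $|\nu'|<\eta$. Call the other points of $\partial E\cap K$ *bad*. Let $\theta(y)$ count the good points over $y$, and assume
$$|\theta*\phi_r(y)-Q|<\tfrac12\qquad(y\in D_\rho,\ \rho/10\le r\le\rho).\tag{2.1}$$
Put
$$\gamma=\mu_E(\text{bad points})+\min\Big\{\|H-n\|_{L^1(\mu_E\llcorner K)}^{n/(n-1)},\ \|H-n\|^2_{L^2(\mu_E\llcorner K)}\Big\}.$$
Then $\int_{D_\rho}|\theta-Q|\le C\gamma$. Consequently:

(i) For $y\in D_\rho$ outside a set of measure at most $C\gamma$, the fibre meets $\partial E$ in exactly $Q$ points, all good.

(ii) The part of $\partial E\cap K$ over a Borel set $Z\subset D_\rho$ has area at most $C(|Z|+\gamma)$.

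*Proof.* Let $y\in D_\rho$ be a Lebesgue point with $\theta(y)\ne Q$. Take the largest $r<\rho/10$ with $|\theta*\phi_r(y)-Q|=\frac12$. Since $\theta*\phi_{10r}(y)<Q+\frac12$,
$$\int_{D_{5r}(y)}\theta\le Cr^n.\tag{2.2}$$
Let $K'=D_r(y)\times(-2\rho,2\rho)$. We claim that, for small $\eta$, one of the following holds:

1. The bad points in $K'$ have area at least $\eta r^n$.
2. $\mu_E(K')\le Cr^n$ and $\int_{K'}|H-n|\,d\mu_E\ge\eta r^{n-1}$.

Suppose both fail along a sequence with $\eta\to0$. By (2.2), $\mu_E(K')\le Cr^n$. By the coarea formula, we can cut $\partial E\cap K'$ at one level in $(\rho,2\rho)$ and one in $(-2\rho,-\rho)$, along slices of $\mathcal H^{n-1}$-measure at most $\eta r^n/\rho$. The part between these levels has total first variation $o(r^{n-1})$.

Rescale this part by $1/r$ and project it to $D_1\times(\mathbb R/\mathbb Z)$. By Allard's compactness theorem, a subsequence converges to a stationary integral varifold with horizontal tangent planes. By the area formula, the projection of its mass to $D_1$ has integer density. Testing with horizontal fields $X(y)$ shows that this density is constant. Thus $\theta*\phi_r(y)=Q\pm\frac12$ tends to an integer, a contradiction.

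Choose disjoint discs $D_{r_j}(y_j)$ whose fivefold enlargements cover almost all of $\{\theta\ne Q\}\cap D_\rho$. By (2.2), $\int_{D_\rho}|\theta-Q|\le C\sum r_j^n$. Discs of the first kind contribute at most a constant times the area of the bad points.

For discs of the second kind, $\sum r_j^n\le(\sum r_j^{n-1})^{n/(n-1)}$ gives the $L^1$ bound. Cauchy–Schwarz gives $\int_{K'}|H-n|^2\ge cr_j^{n-2}\ge cr_j^n$, and hence the $L^2$ bound. Statements (i) and (ii) follow from the area formula. ∎

**Lemma 3 (limits).** Let $E_k$ be regular in $O$, with bounded perimeters and $\int_O|H-n|\,d\mu_{E_k}\to0$. Along a subsequence, $E_k\to E$ in $L^1_{\rm loc}(O)$ and $\partial E_k$ converges to an integral varifold $V$ with
$$\delta V(X)=n\int_E\operatorname{div}X.$$
In particular, the mean curvature of $V$ is bounded by $n$.

Moreover, $\|V\|$-almost every point $q$, of multiplicity $Q$, has the following properties.

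(i) There are arbitrarily small cylinders about $q$ in which, for large $k$, at least half of the fibres over $D_\rho$ meet $\partial E_k$ in exactly $Q$ points, all good.

(ii) $Q$ is odd if and only if $q\in\partial^*E$.

Property (ii) is a case of a theorem of White [18].

*Proof.* The first assertions follow from Allard's compactness theorem and $\mu_E\le\|V\|$.

Let $q$ be a point where the blow-up of $V$ is a plane of multiplicity $Q$, and take that plane horizontal. For small $\rho$ and large $k$, (2.1) holds, and $\limsup_k\gamma=o(\rho^n)$. Lemma 2 gives (i).

On these fibres, the values of $\chi_{E_k}$ for $z>\rho$ and for $z<-\rho$ differ exactly when $Q$ is odd. Almost every $q$ either has density $0$ or $1$ for $E$, or lies in $\partial^*E$ with the same tangent plane. This gives (ii). ∎

The last lemma is a level-set argument of De Giorgi–Stampacchia type.

**Lemma 4 (level sets).** There is $m_0=m_0(n)\in(0,1)$ such that, for each $A\ge1$, the following holds with some $C=C(n,A)>A$. Let $E$ be admissible, $0<\delta\le1$, $\varepsilon_1\le\delta$, and let $u$ be Lipschitz. Put $m(t)=\mu_E(u>t)$ and $T=Ch(\delta)$. Suppose that, for some $0\le t_0\le Ah(\delta)$,
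$$m(t_0)\le m_0,\qquad\int_{\{t_0<u<T\}}|\nabla^Tu|^2\,d\mu_E\le A\delta T .$$
Then $m(T)\le C\delta^{n/(n-1)}$.

*Proof.* For almost every $t$, Michael–Simon gives
$$m(t)^{(n-1)/n}\le C_n\big(\mathcal H^{n-1}(\partial^*E\cap\{u=t\})+\delta+m(t)\big).$$
Suppose the conclusion fails, with $m_0$ small and $C$ large. Then the last two terms can be absorbed for $t\in(t_0,T)$.

Let $I_j$ be the interior of the interval $\{t\in(t_0,T):2^{-j-1}<m(t)\le2^{-j}\}$, and put $e_j=\int_{\{u\in I_j\}}|\nabla^Tu|^2d\mu_E$. The coarea formula and Cauchy–Schwarz give
$$|I_j|\,2^{-j(n-1)/n}\le C_n2^{-j/2}e_j^{1/2}.$$
Only indices with $1\le2^j\le\delta^{-n/(n-1)}$ occur. Therefore
$$(T-t_0)^2\le C_n\sum_je_j\sum_j2^{j(n-2)/n}\le C_nAT\,h(\delta).$$
This is false for large $C$. ∎

## 3. Compactness

**Theorem 5.** Let $E_k$ be admissible, with bounded perimeters and $\varepsilon_1(E_k)\to0$. Along a subsequence there are $N\ge0$ and points $x_i^k$ such that $\liminf_k|x_i^k-x_j^k|\ge2$ for $i\ne j$, and
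$$\Big\|\chi_{E_k}-\sum_{i=1}^N\chi_{B_1(x_i^k)}\Big\|_{L^1}\to0,\qquad P(E_k)\to NP(B).$$

*Proof.* **Step 1: local limits.** Apply Lemma 3 to any translates of $E_k$, and put $M=\operatorname{spt}\|V\|$. The monotonicity formula gives $\|V\|(B_r(x))\ge cr^n$ for $x\in M$ and $r\le1$. Since the mass is finite, $M$ is compact and countably $\mathcal H^n$-rectifiable.

Up to a null set, the limit set is a bounded open set $\Omega$ that is a union of components of $\mathbb R^{n+1}\setminus M$. Testing with $X=x$ gives
$$\|V\|(\mathbb R^{n+1})=(n+1)|\Omega|.\tag{3.1}$$

**Step 2: if $G\subset\Omega$ is a smooth open set and $p\in\partial G\cap\partial\Omega$, then $H_G(p)\ge n$.** The equation for $V$ does not give this directly, because it allows two opposite sheets to merge into a minimal hypersurface.

Suppose $H_G(p)<n$. After shrinking $G$ slightly, we may assume $\overline G\subset\Omega\cup\{p\}$. Then $\|V\|(\overline G)=0$. Hence $G_k=G\cap E_k$ converges to $G$ in volume and in perimeter.

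Choose a smooth compactly supported field $Z$ with $|Z|\le1$ that equals the gradient of the signed distance near $\partial G$. Fix $r$ small, so that in particular $\operatorname{div}Z<n$ on $\overline{B_r(p)}$.

Let $F_k$ minimize $J$ among subsets of $E_k$ that agree with $G_k$ outside $B_r(p)$. By Lemma 1,
$$\int_{B_r(p)}|H_{F_k}-n|\,d\mu_{F_k}\le\varepsilon_1(E_k).$$
Let $F$ be a limit of $F_k$, and let $V'$ be the limit varifold in $B_r(p)$ given by Lemma 3. Comparison with $G_k$ yields
$$\|V'\|(B_r(p))\le P(G;\overline{B_r(p)})+n|B_r|\le(1+Cr)|D_r|.\tag{3.2}$$
Comparison with $F_k\cup G_k$ and submodularity yield $J(F_k\cap G_k)\le J(G_k)$. Passing to the limit and applying the divergence theorem to $Z$,
$$0\ge J(F\cap G)-J(G)\ge\int_{G\setminus F}(n-\operatorname{div}Z).$$
Since $G\setminus F\subset B_r(p)$, it follows that $G\subset F$.

Suppose $p\in\operatorname{spt}\|V'\|$. By (3.2) and Allard's regularity theorem, near $p$ the varifold $V'$ is a $C^{1,\alpha}$ hypersurface of multiplicity one. By Lemma 3(ii), this hypersurface bounds $F$. It therefore has mean curvature $n$ and is smooth. Since $G\subset F$ touches it at $p$, we get $H_G(p)\ge n$, a contradiction.

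So $p\notin\operatorname{spt}\|V'\|$. In a small ball $O$ about $p$ we then have $P(F_k;O)\to0$ and $|O\setminus F_k|\to0$. Since $p\in M$, Lemma 3(i) provides a cylinder in $O$ in which a fixed proportion of the fibres meet $\partial E_k$. Such a fibre is not contained in $F_k$, so it either meets $\partial F_k$ or misses $F_k$. Both kinds of fibres have measure tending to zero. This contradiction proves the claim.

**Step 3: $\Omega$ is a union of unit balls.** We use a distance-function form of the Heintze–Karcher and Montiel–Ros argument; compare [4, 10, 12].

The function $d=\operatorname{dist}(\cdot,\Omega^c)$ is locally semiconcave in $\Omega$. At almost every $x\in\Omega$ it is twice differentiable, with $D^2d\,\nabla d=0$. At such a point put $t=d(x)$ and $e=-\nabla d(x)$, so that $p=x+te\in\partial\Omega$. The eigenvalues $\kappa_i$ of $-D^2d(x)$ on $e^\perp$ satisfy $\kappa_i\ge-1/t$.

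For $\alpha>0$, take the paraboloid through $x$ with outer normal $e$ and curvatures $k_i=\kappa_i+\alpha$ in the corresponding eigendirections. Near $x$ it lies in $\{d\ge t\}$. Its parallel hypersurface at distance $t$ is smooth near $p$ and has its inner side in $\Omega$. Step 2 gives
$$\sum_i \frac{k_i}{1+tk_i}\ge n.$$
By concavity, the mean $\bar k$ of the $k_i$ satisfies $\bar k\ge1+t\bar k>0$. Letting $\alpha\to0$, we obtain $d\le1$ and $-(1-d)\Delta d\ge n$ almost everywhere. Hence the locally semiconvex function $w=(1-d)^2/2$ satisfies $\Delta w\ge n+1$ as a measure on $\Omega$.

By [2, Theorem 2.104], a compact rectifiable set with the density bound of Step 1 has Minkowski content equal to its area. That is, $t^{-1}|\{\operatorname{dist}(\cdot,M)<t\}|\to2\mathcal H^n(M)$ as $t\to0$. The coarea formula and lower semicontinuity give
$$\liminf_{t\to0} t^{-1}|\{0<\operatorname{dist}(\cdot,\Omega)<t\}|\ge P(\Omega).$$
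Subtracting, and using Lemma 3(ii) and (3.1),
$$\limsup_{t\to0}t^{-1}|\{0<d<t\}|\le2\mathcal H^n(M)-P(\Omega)\le\|V\|(\mathbb R^{n+1})=(n+1)|\Omega|.$$

Test $\Delta w$ with $\min\{1,(d-t^2)^+/t\}$ and use $|\nabla w|\le1$. This gives $(\Delta w)(\Omega)\le(n+1)|\Omega|$. Therefore $\Delta w=n+1$, and $w$ is smooth.

Taking the Laplacian of $|\nabla w|^2=2w$ gives $|D^2w|^2=n+1$, so $D^2w=I$. On each component of $\Omega$ we thus have $d=1-|x-x_0|$ for some $x_0$, and the component is a unit ball. Now (3.1) gives $\|V\|=\mu_\Omega$.

**Step 4: no mass is lost.** Repeat the argument whenever a sequence of unit balls, diverging from the centres already found, carries perimeter bounded away from zero. Each repetition finds a new sphere, so the process stops.

Consider the unit grid cubes $q$ whose doubles $2q$ miss $\bigcup_iB_{3/2}(x_i^k)$. For these cubes $\sup_q\mu_{E_k}(q)\to0$, and Michael–Simon gives
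$$\mu_{E_k}(q)\le C\mu_{E_k}(q)^{1/n}\int_{2q}(1+|H|)\,d\mu_{E_k}.$$
Their total perimeter therefore tends to zero. The other cubes are handled by local convergence. Finally, apply the Sobolev inequality to $\chi_{E_k}$ times a cutoff vanishing near the balls. It shows that the remaining volume tends to zero. ∎

### Conventions for Sections 4 and 5

A *bubbling sequence* is one that satisfies the hypotheses and the conclusion of Theorem 5, with $N\ge1$. We suppress $k$ and pass to subsequences freely. Constants may depend on the sequence but not on $k$, and estimates hold for large $k$. Put
$$B_i=B_1(x_i),\quad \Sigma=\bigcup_i\partial B_i,\quad s_i=|x-x_i|-1,\quad\xi_i=\nabla s_i.$$
We may assume that each $x_i-x_j$ converges or tends to infinity. By Reshetnyak's theorem, $\partial E-x_i$ converges to a union of spheres as an oriented varifold. Moving the centres by $o(1)$ does not affect this.

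A *chart* is a rigidly moved cylinder $K_\rho$, with $\rho\ll\eta$ independent of $k$, of one of two types.

- **Type $Q=1$.** The origin lies on one sphere, and the axis passes through its centre. Put $L=1$.
- **Type $Q=2$.** The axis passes through two centres at distance $2L\to2$, and the origin is their midpoint.

In both cases all other balls stay a fixed distance from the chart. After relabelling, the spheres in the chart are the graphs of
$$p_1(y)=\sqrt{1-|y|^2}-L\quad\text{and, if }Q=2,\quad p_2=-p_1.$$
We choose boundedly many charts whose cores $K_{\rho/4}$ cover a neighbourhood of $\Sigma$ of fixed width. Varifold convergence gives (2.1) in each chart.

## 4. Separated bubbles

Suppose $\liminf|x_i-x_j|>2$ for $i\ne j$. Fix $\sigma<1/(10n)$ such that the balls $B_{1+4\sigma}(x_i)$ are disjoint. Let $s$ be the signed distance to $U=\bigcup B_i$. Put $\xi=\nabla s$, $\mu=\mu_E$, and
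$$\mathcal E=\int_{\{|s|<\sigma\}}(|\nu-\xi|^2+s^2)\,d\mu+\mu(|s|\ge\sigma).$$
Then $\mathcal E\to0$.

**Proposition 6.** After moving the centres by $o(1)$,
$$|E\Delta U|\le C\varepsilon_1,\qquad \mu\big(|s|>Ch(\varepsilon_1)\big)\le C\omega(\varepsilon_1),$$
$$\big|J(E)-N|B|\big|+\mathcal E\le C\min\{\omega(\varepsilon_1),\varepsilon_2^2\}.$$

*Proof.* Replace $x_i$ by the barycentre of $E\cap B_{1+3\sigma}(x_i)$. Put $g=\chi_E-\chi_U$ and $\delta=\varepsilon_1+\mathcal E$. We may assume $\delta>0$. Let $\zeta=\zeta(s)$ be a cutoff equal to $1$ for $|s|\le\sigma$ and supported in $|s|<2\sigma$.

**Step 1: volume terms.** Since $\|g\|_{L^1}\to0$, the relative isoperimetric inequality gives, for fixed $t\in(0,\sigma]$,
$$\int_{\{|s|>t\}}|g|\le C_t\,\mu(|s|>t).\tag{4.1}$$
Apply the divergence theorem to $\zeta s^2\xi$. Since $\operatorname{div}(s^2\xi)=s(2+ns/(1+s))$ and $gs\ge0$, we obtain
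$$\int|g|\min\{|s|,1\}\le C\mathcal E.\tag{4.2}$$
Consequently
$$J(E)-J(U)=\int(1-\zeta\xi\cdot\nu)\,d\mu+\int g\,(\operatorname{div}(\zeta\xi)-n)=O(\mathcal E).\tag{4.3}$$

**Step 2: the linearized equation.** Work near one sphere, centred at $0$. Extend $\varphi\in C^\infty(\mathbb S^n)$ homogeneously of degree zero. Set $X=\varphi x$ and $Y=ns\varphi\xi+|x|\nabla\varphi$. Then
$$\operatorname{div}^TX-nX\cdot\nu=n\varphi(1-x\cdot\nu)-(\nu\cdot\nabla\varphi)(x\cdot\nu)=-Y\cdot\nu+O(\|\varphi\|_{C^1}|\nu-\xi|^2),$$
$$\operatorname{div}Y=|x|^{-1}\big(\Delta_{\mathbb S^n}\varphi+n\varphi+n(n+1)s\varphi\big).$$
Test the first variation with $\zeta X$, and apply the divergence theorem to $\zeta Y$, which is tangent to the sphere. Define
$$\bar g(\xi)=\int g(r\xi)\,\zeta(r-1)\,r^{n-1}dr.$$
Using (4.2), we obtain
$$\Big|\int_{\mathbb S^n}\bar g\,(\Delta\varphi+n\varphi)\Big|\le C\delta\|\varphi\|_{C^1}.$$
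The barycentre condition and (4.2) give $|\int \bar g\,\xi|\le C\mathcal E$.

The kernel of $\Delta+n$ consists of the linear functions. Hence every smooth $\psi$ with $|\psi|\le1$ is the sum of a bounded linear function and $(\Delta+n)\varphi$, with $\|\varphi\|_{C^1}\le C$. It follows that $\|\bar g\|_{L^1}\le C\delta$.

If $g$ takes both signs on a radial segment in $\{|s|<2\sigma\}$, that segment contains a point of $\partial E$ that is singular or has $\nu\cdot\xi\le0$. Such directions have measure at most $C\mathcal E$. With (4.1), this proves the first of the estimates
$$\|g\|_{L^1}\le C\delta,\qquad\int_{\{|s|<\sigma\}}|s|\,d\mu\le C\delta.\tag{4.4}$$
The second follows from the first by applying the divergence theorem to $\zeta|s|\xi$.

**Step 3: tilt.** For $0<t\le\sigma$, let $\beta=\max\{-t,\min\{s,t\}\}$. The field $X=\beta\,(x-x_i)$ satisfies
$$\operatorname{div}^TX-nX\cdot\nu=(1+s)\chi_{\{|s|<t\}}|\nabla^Ts|^2-n\beta s+O(t|\nu-\xi|^2).$$
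Testing with $\zeta X$ near each sphere gives
$$\int_{\{|s|<t\}}|\nabla^Ts|^2d\mu\le C\int|\beta||H-n|\,d\mu+C\int_{\{|s|<\sigma\}}|\beta s|\,d\mu+Ct\mathcal E.\tag{4.5}$$
By (4.4), the right side is at most $Ct\delta$. Also $\mu(|s|>A\delta)\le C/A+\mathcal E$, which is at most $m_0$ for large $A$. Lemma 4 with $u=|s|$ therefore gives
$$\mu(|s|>Ch(\delta))\le C\omega(\delta).\tag{4.6}$$
Let $\mathcal E'$ be defined like $\mathcal E$, with $|\nabla^Ts|^2$ in place of $|\nu-\xi|^2$. Then (4.4)–(4.6) give $\mathcal E'\le C\omega(\delta)$.

**Step 4: orientation.** We claim that
$$\mathcal E\le C\gamma',\qquad \gamma':=\mathcal E'+\min\{\varepsilon_1^{n/(n-1)},\varepsilon_2^2\}.\tag{4.7}$$
Where $\nu\cdot\xi\ge0$, we have $|\nu-\xi|^2\le2|\nabla^Ts|^2$. So it suffices to bound the area where $\nu\cdot\xi<0$.

Use charts with $\rho\ll\sigma$. The bad points, and the points outside all cores, have area at most $C\mathcal E'$. By Lemma 2, up to area $C\gamma'$ we need only consider fibres with a single boundary point, which is good. If $\nu\cdot\xi<0$ at that point, then $g=1$ on the part $z>\rho$ of the fibre. By (4.1), such fibres have measure at most $C\mathcal E'$. Lemma 2(ii) now proves (4.7).

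It follows that $\mathcal E\le C\omega(\delta)=o(\delta)$, so $\delta\le2\varepsilon_1$. This proves all assertions involving $\varepsilon_1$.

**Step 5: the $L^2$ bound.** We may assume $\varepsilon_2\to0$. Put $S=\mathcal E+\varepsilon_2^2$ and $q=2n/(n-1)$, and fix a small $t$. Michael–Simon applied to $\beta^2$ gives $\|\beta\|_{L^q}^2\le CS$. Hence
$$\mu(|s|\ge t)\le C_tS^{q/2}=o(S).$$
By (4.4), $\|\beta\|_{L^1}\le C\varepsilon_2$. Interpolation gives $\|\beta\|_{L^2}^2\le tS+C_t\varepsilon_2^2$. Now (4.5) and (4.7) yield
$$\mathcal E\le C\big(\varepsilon_2^2+\|\beta\|_{L^2}^2+\mu(|s|\ge t)+t\mathcal E\big)\le CtS+o(S)+C_t\varepsilon_2^2,$$
with $C$ independent of $t$. For small $t$ we conclude that $\mathcal E\le C\varepsilon_2^2$. ∎

## 5. Touching bubbles

**Proposition 7.** Consider any bubbling sequence with $\varepsilon=\varepsilon_1>0$. After moving the centres by $o(1)$,
$$\Big\|\chi_E-\sum\chi_{B_i}\Big\|_{L^1}\le C\varepsilon,\qquad|x_i-x_j|\ge2-Ch(\varepsilon)\quad(i\ne j),$$
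$$\big|J(E)-N|B|\big|+\mu_E\big(\operatorname{dist}(\cdot,\Sigma)>Ch(\varepsilon)\big)\le C\omega(\varepsilon).$$
Moreover, every point of $\Sigma$ is within $Ch(\varepsilon)$ of $\partial E$.

*Proof.* **Step 1: extracting single bubbles.** Put $J'=P-(n+2)|\cdot|$. By the isoperimetric inequality, we can fix a small $\sigma$ such that $J'(A)>0$ whenever $0<|A|\le|B_{1+\sigma}(0)\setminus B|$. Let $F_i$ minimize $J'$ among subsets of $E\cap B_{1+\sigma}(x_i)$.

Translate so that $x_i=0$. Comparing with $E\cap B_{1+t}(0)$, for small $t$ chosen by the coarea formula, gives
$$\limsup J'(F_i)\le J'(B)=-|B|.$$
Any limit $F$ of $F_i$ lies in a union of disjoint unit balls that includes $B$. So $J'(F)=J'(F\cap B)+J'(F\setminus B)$. The divergence theorem for the field $x$ gives $J'(F\cap B)\ge-|F\cap B|$. Hence $F=B$ and $P(F_i)\to P(B)$.

Comparison with $F_i\setminus B_r(x)$ gives the usual density bound $|F_i\cap B_r(x)|\ge cr^{n+1}$, for $x$ in the support of $F_i$ and $r\le c$. Thus $F_i\subset B_{1+o(1)}(x_i)$.

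By Lemma 1, $F_i$ is admissible. Its mean curvature is $n+2$ on $\Gamma_i=\partial F_i\cap E$ and equals $H_E$ elsewhere. Put $a=\sum_i\mathcal H^n(\Gamma_i)$. Minkowski's identity, obtained by testing with $x-x_i$, reads
$$n\big(P(F_i)-(n+1)|F_i|\big)=2\int_{\Gamma_i}(x-x_i)\cdot\nu\,d\mathcal H^n+O(\varepsilon).\tag{5.1}$$
The left side tends to zero, and $\int|1-(x-x_i)\cdot\nu|\,d\mu_{F_i}\to0$. Hence $a\to0$.

Since $\varepsilon_1(F_i)\le\varepsilon+2a$, Proposition 6 applies to each $F_i$. From now on we use the centres it provides.

For $x\in\partial E$, let $\ell(x)=\#\{i:x\in\partial F_i\}$. Put
$$S=\{\ell=0\},\qquad b=\int|1-\ell|\,d\mu_E,\qquad \delta=\varepsilon+a+b.$$
Abbreviate $h=h(\delta)$ and $\omega=\omega(\delta)$. Proposition 6 gives $|F_i\Delta B_i|\le C\delta$ and
$$\mu_{F_i}(|s_i|>Ch)+\int|\nu-\xi_i|^2d\mu_{F_i}+\big|J(F_i)-|B|\big|\le C\omega.\tag{5.2}$$
On $\partial E\cap\partial F_i\cap\partial F_j$, $i\ne j$, the normals agree, whereas $|\xi_i-\xi_j|\ge1$. Therefore
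$$\int(\ell-1)^+d\mu_E\le C\omega(\varepsilon+a),\qquad b=P(E)-\sum P(F_i)+a+2\int(\ell-1)^+d\mu_E.\tag{5.3}$$
In particular $\delta\to0$. We will prove the estimates with $\delta$ in place of $\varepsilon$, and then show that $\delta\le C\varepsilon$.

For a bounded function $\Phi(x,\nu)$, define
$$W(\Phi)=\int\Phi\,d\mu_E-\sum_i\int\Phi\,d\mu_{F_i}=\int(1-\ell)\Phi\,d\mu_E-\sum_i\int_{\Gamma_i}\Phi\,d\mathcal H^n.$$
The first variation formulas for $E$ and the $F_i$ give
$$|W(\operatorname{div}^TX)|\le C\delta\|X\|_\infty.\tag{5.4}$$
Call a set of $n$-dimensional measure at most $C\omega$ *negligible*. In a chart, "for most $y$" means for all $y\in D_\rho$ outside a negligible set.

**Step 2: overlap.** Apply Lemma 2, with one sheet, to each $F_i$ that meets a given chart. By (5.2), for most $y$ the fibre meets $\partial F_i$ at one good point $(y,f_i(y))$, with $|f_i-p_i|\le Ch$. Since $F_i\subset B_{1+o(1)}(x_i)$, on this fibre $F_1=\{z<f_1\}$ and, if $Q=2$, $F_2=\{z>f_2\}$.

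If $f_1>f_2$, then $(y,f_1)\in F_2\subset E$, so this point lies in $\Gamma_1$. Hence $|\{y\in D_\rho:p_1>Ch\}|\le C\delta$. This forces $1-L\le Ch+C\delta^{2/n}\le Ch$. Thus
$$|x_i-x_j|\ge2-Ch\qquad(i\ne j).\tag{5.5}$$

**Step 3: height and tilt of $\partial E$.** Let $h\le t\le\sigma$. If $i\ne j$, $|s_i|\le t$ and $|s_j|\le Ch$, the parallelogram identity and (5.5) give $|\xi_i+\xi_j|^2\le Ct$. By (5.2), for all $i$ and $j$,
$$\int_{\Gamma_j\cap\{|s_i|<t\}}|\nabla^Ts_i|^2\le C\omega+Cta\le C\delta t.$$
With the cutoff $\zeta$ of Section 4, use (5.4) for $X=\zeta(s_i)\max\{-t,\min\{s_i,t\}\}\,\xi_i$. Here $\operatorname{div}^TX=\chi_{\{|s_i|<t\}}|\nabla^Ts_i|^2+O(t)$. Together with (5.3), this gives
$$\int_{S\cap\{|s_i|<t\}}|\nabla^Ts_i|^2d\mu_E\le C\delta t.\tag{5.6}$$

Apply Lemma 4 with $u=\min_i|s_i|=\operatorname{dist}(\cdot,\Sigma)$ and $t_0=Ch$. Its hypotheses hold because of (5.6), because $\mu_E(S)\le b\to0$, and because $(\partial E\setminus S)\cap\{u>t_0\}$ is negligible by (5.2). We obtain
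$$\mu_E(\operatorname{dist}(\cdot,\Sigma)>Ch)\le C\omega.\tag{5.7}$$

**Step 4: matching the sheets.** By (5.2), (5.6) and (5.7), the bad points of $\partial E$ in each chart are negligible. By Lemma 2, for most $y$ the fibre meets $\partial E$ in exactly $Q$ good points, at heights $u_i(y)$. By Lemma 2(ii), the parts of $\partial E$ and $\partial F_i$ over any negligible set are negligible.

Since $F_i\subset E$, on these fibres we have
$$\begin{aligned}&E=\{z<u_1\},&& f_1\le u_1&&(Q=1),\\ &E=\{z<u_1\}\cup\{z>u_2\},&& f_1\le u_1<u_2\le f_2&&(Q=2).\end{aligned}$$
Moreover $u_i=f_i$ unless $(y,f_i)\in\Gamma_i$, which happens on a set of measure at most $a$. We claim that
$$|u_i-p_i|\le Ch\quad\text{for most }y.\tag{5.8}$$
For $Q=1$ this follows from (5.7). For $Q=2$ we must show that a sheet rarely lies near the wrong sphere.

Choose $C_1$ so that, in the chart, the part of $\partial E$ at vertical distance greater than $C_1h$ from both spheres is negligible, and so that $|f_i-p_i|\le C_1h$ for most $y$. Put
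$$A=\{y\in D_\rho:p_2(y)>2C_1h\}.$$
Outside $A$ we have $|p_1-p_2|\le Ch$ by (5.5), so (5.8) holds there.

The part of $\partial E$ in $A\times(-C_1h,C_1h)$ is negligible. Hence, for some $|z_0|<C_1h$, the slice $A_0=\{y\in A:(y,z_0)\in E\}$ has relative perimeter at most $C\omega/h=C\delta$ in $A$. Also $|A_0|\le C\delta$, because $u_i=f_i$ outside a set of measure $C\delta$.

The set $A$ is a disc or an annulus with inner radius $o(1)$. Since $n\ge2$, its relative isoperimetric constant is uniformly bounded. Thus $|A_0|\le C\delta^{n/(n-1)}\le C\omega$. For most $y\in A$ we therefore have $u_1\le z_0\le u_2$, which excludes the wrong sphere. This proves (5.8).

Since $\omega\le h^n$, (5.8) also shows that every point of $\Sigma$ is within $Ch$ of $\partial E$.

**Step 5: comparing volumes and perimeters.** Put $g=\chi_E-\sum\chi_{F_i}$. On most fibres $\int|g|\,dz=\sum|u_i-f_i|$. This sum is at most $Ch$, and it vanishes outside a set of measure $a$. Hence, in each chart,
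$$\int_{D_\rho\times(-2\rho,2\rho)}|g|\le C\omega,\qquad \sum_i\int_{\text{most }y}|u_i-f_i|\le C\omega.\tag{5.9}$$
Take a partition of unity near $\Sigma$, with uniformly bounded gradients, subordinate to the cylinders $K_{\rho/2}$ of the charts. Let $\psi$ be one minus its sum. By (5.2), (5.7) and (5.9), the total variation of $\psi g$ is at most $C\omega$. Since $\{g\ne0\}$ has bounded measure, the Sobolev inequality gives
$$\|g\|_{L^1}\le C\omega.\tag{5.10}$$

Let $\varphi$ be one member of the partition. In its chart put $\Xi=\big(y,\operatorname{sgn}(\nu_z)\sqrt{1-|y|^2}\big)$, with $\operatorname{sgn}0=1$. Then
$$1=y\cdot\nu'+|\nu_z|\sqrt{1-|y|^2}+\tfrac12|\nu-\Xi|^2.$$
Multiply by $\varphi$ and apply $W$ to each term.

- The first term gives $\int g\operatorname{div}_y(\varphi y)=O(\omega)$.
- By the area formula and (5.9), the second gives
$$\sum_i\int_{\text{most }y}\big(\varphi(y,u_i)-\varphi(y,f_i)\big)\sqrt{1-|y|^2}\,dy+O(\omega)=O(\omega).$$
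- For the third, only $S$, the $\Gamma_i$ and a negligible set contribute. At $(y,u_i)$ and $(y,f_i)$ we have $\Xi=\xi_i(y,p_i(y))$ and $\nu\cdot\xi_i>0$. By (5.8) and $|f_i-p_i|\le Ch$, it follows that $|\nu-\Xi|^2\le4|\nabla^Ts_i|^2+Ch^2$ there. By (5.2) and (5.6), this term is also $O(\omega)$.

Also $W(\psi)=O(\omega)$. Summing, we get
$$P(E)-\sum_iP(F_i)=O(\omega).\tag{5.11}$$
With (5.2) and (5.10), this gives $|J(E)-N|B||\le C\omega$.

**Step 6: the linear bound.** Group together the centres that remain at bounded mutual distance. Choose a uniformly bounded, uniformly Lipschitz field $X$ with $DX=I$ on $\bigcup_iB_2(x_i)$, using a different origin for each group. Testing $E$ with $X$, and using (5.7) and (5.10), gives
$$P(E)-(n+1)|E|=O(\varepsilon+\omega).$$
On the other hand, (5.2) shows that $(x-x_i)\cdot\nu\ge\frac12$ on $\partial F_i$ outside a negligible set. Summing (5.1),
$$n\sum_i\big(P(F_i)-(n+1)|F_i|\big)\ge a-C(\varepsilon+\omega).$$
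By (5.10) and (5.11), these two estimates give $a\le C(\varepsilon+\omega)$. By (5.3) and (5.11), $b\le a+C\omega$. Therefore
$$\delta\le C\varepsilon+C\omega(\delta).$$
Since $\omega(\delta)=o(\delta)$, we conclude that $\delta\le C\varepsilon$. All the assertions follow. ∎

## 6. Proof and optimality of Theorem A

We first bound $\lambda$; compare [10].

**Lemma 8.** Let $E$ be admissible, with $v/2\le|E|\le2v$ and $P(E)\le P_0$. If $\|H-\lambda\|_{L^1}\le c$, then $c\le\lambda\le C$. Here $c,C>0$ depend only on $n,v,P_0$.

*Proof.* By the relative isoperimetric inequality on unit cubes, some cube contains a definite volume of $E$. Centre it at $0$. The same inequality in a fixed ball $B_R(0)$ containing the cube, with $|B_R|\ge4v$, gives $P(E;B_R(0))\ge c$.

The field $X=\nabla\sqrt{1+|x|^2}$ satisfies $|X|\le1$ and $0<DX\le I$. So both $\int_E\operatorname{div}X$ and $\int\operatorname{div}^TX\,d\mu_E$ lie between positive constants. The claim follows from
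$$\Big|\lambda\int_E\operatorname{div}X-\int\operatorname{div}^TX\,d\mu_E\Big|\le\|H-\lambda\|_{L^1}.\qquad∎$$

*Proof of Theorem A.* If $\varepsilon=0$, rescale and apply Theorem 5 to a constant sequence. Otherwise, arguing by contradiction, it suffices to prove (a)–(c) and the separation bound along a subsequence of any sequence with $\varepsilon\to0$.

By Lemma 8, $R=n/\lambda$ is bounded above and below. Rescale by $1/R$ and apply Theorem 5 and Proposition 7. This gives $N\ge1$ balls of radius $R$ with $|v-N|B_R||\le C\varepsilon$. Hence $|r-R|\le C\varepsilon$, and (a) and the separation bound follow.

The function $t\mapsto P(B_t)-\lambda|B_t|$ is critical at $R$. Therefore
$$P(E)-NP(B_r)=R^n\big(J(E/R)-N|B|\big)+O(\varepsilon^2).\tag{6.1}$$
This proves (b).

For (c), let $x\in\partial E$ and $m(t)=\mu_E(B_t(x))$. If the $L^n$ deficit is small, Michael–Simon and Hölder give $m'\ge cm^{(n-1)/n}$ as long as $m$ is small. Thus $m(t)\ge c\min\{t^n,1\}$. The area bound in Proposition 7 and $\omega\le h^n$ then place $x$ within $Ch(\varepsilon)$ of the spheres. The reverse inclusion is part of Proposition 7.

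Finally, a sequence violating (d) has $L^2$ deficit tending to zero. After rescaling it is a bubbling sequence with separated centres. Proposition 6 and (6.1) give a contradiction. ∎

### Optimality

Nearly round ellipsoids show that (a) is optimal.

For (b) and (c), take a Delaunay unduloid $|y|=\varrho(z)$ with $H=n$ and small parameter $\alpha>0$:
$$(1+\varrho'^2)^{-1/2}=q(\varrho):=\varrho+\alpha\varrho^{1-n}.$$
Its extreme radii are $\varrho_-\sim\alpha^{1/(n-1)}$ and $\varrho_+=1-\alpha+O(\alpha^2)$. Keep the part between two consecutive bulges, at $z=\pm L(\alpha)$, and close it with hemispheres of radius $\varrho_+$. The resulting set $E_\alpha$ is $C^{1,1}$, and $\|H-n\|_{L^p}\asymp\alpha$ for every $1\le p\le\infty$.

We have $L=\int_{\varrho_-}^{\varrho_+}q(1-q^2)^{-1/2}d\varrho$. Split this integral at the minimum point $((n-1)\alpha)^{1/n}$ of $q$. In the inner part substitute $\varrho=\varrho_-t$. In the outer part use $d\varrho=dq+(n-1)\alpha\varrho^{-n}d\varrho$.

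- For $n\ge3$, the two parts are $(c_n+o(1))\varrho_-$ and $1+O(\alpha^{2/n})$, where $c_n=\int_1^\infty(t^{2n-2}-1)^{-1/2}dt$.
- For $n=2$, they are $\frac12\alpha\log\frac1\alpha+O(\alpha)$ and $1+\frac12\alpha\log\frac1\alpha+O(\alpha)$.

Thus $L=1+(c_n+o(1))h(\alpha)$, with $c_2=1$.

Each half of the unduloid contributes $|\mathbb S^{n-1}|(\alpha L+I)$ to $J$, where $I(\alpha)=\int_{\varrho_-}^{\varrho_+}\varrho^{n-1}\sqrt{1-q^2}\,d\varrho$. Since $I'=-L$,
$$J(E_\alpha)-2|B|=2|\mathbb S^{n-1}|\Big(\alpha L(\alpha)-\int_0^\alpha L\Big)+O(\alpha^2)\asymp\omega(\alpha).$$
By (6.1), after rescaling to fixed volume, (b) is optimal. In particular, (d) fails without separation.

Now suppose two spheres of radius $1+O(\alpha)$ are within Hausdorff distance $d$ of $\partial E_\alpha$. Their centres are then within $C(d+\alpha)$ of $(0,\pm L)$. The neck lies in $\{z=0\}$, so $d\ge L-1-C(d+\alpha)$. Hence $d\ge ch(\alpha)$, and (c) is optimal.

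### The half-space

Let a domain in a half-space be bounded by the wall and by a compact $C^2$ hypersurface meeting the wall orthogonally. Its double is $C^{1,1}$, so Theorem A applies to it.

By (a), reflection permutes the centres up to errors $O(\varepsilon)$. We may therefore choose the centres symmetric. The domain is then approximated, with the rates of Theorem A, by half-balls centred on the wall and by balls whose centres have height at least $r-Ch(\varepsilon)$.

## 7. Proof of Theorem B

Write $E_j=E_j^\tau$ and $e_j=P(E_j)+\tau^{-1/2}||E_j|-v|$. We use the following facts from [15, Section 3]; they are the dissipation inequality, the $L^\infty$, $L^1$ and $L^2$ estimates, and the Euler–Lagrange equation.

For $j\ge1$ the set $E_j$ is bounded, and it is admissible by minimality. The sequence $e_j$ is nonincreasing. There are multipliers $\lambda_j$, with $|\lambda_j|=\tau^{-1/2}$ whenever $|E_j|\ne v$, such that
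$$\tau\|H_{E_j}-\lambda_j\|_{L^2}^2\le C(e_{j-1}-e_j).$$
Finally,
$$|E_j\Delta E_{j-1}|\le C\Big(lP(E_0)+\frac\tau l(e_{j-1}-e_j)\Big)\qquad(0<l\le c\sqrt\tau).$$

Put $j=\lfloor t/\tau\rfloor$. By Helly's theorem we may assume that $e_j\to e(t)$ for every $t$. Let $\varepsilon(t)=\liminf_{\tau\to0}\|H_{E_j}-\lambda_j\|_{L^2}$. Sum the two estimates over $j$. Use Fatou's lemma in the first. In the second, take $l$ proportional to $\tau$ and optimize. For $0<s<t$ we obtain
$$\int_s^t\varepsilon^2\le C(e(s)-e(t)),\qquad|E(s)\Delta E(t)|\le C\sqrt{(t-s)(e(s)-e(t))}.\tag{7.1}$$

Define $r_N$ by $N|B_{r_N}|=v$, and put $P_N=NP(B_{r_N})=N^{1/(n+1)}P_1$. Suppose $\varepsilon(t)$ is below a small constant, and take a subsequence realizing the lower limit. By Lemma 8 the multipliers are bounded along it, so $|E_j|=v$ for small $\tau$. Theorem A then gives an $N$ such that
$$|e(t)-P_N|\le C\omega(\varepsilon(t)),\qquad\inf_{x_1,\dots,x_N}\Big\|\chi_{E(t)}-\sum_i\chi_{B_{r_N}(x_i)}\Big\|_{L^1}\le C\varepsilon(t).\tag{7.2}$$

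Since $\varepsilon\in L^2(0,\infty)$, there are times $t_k\to\infty$ with $\varepsilon(t_k)\to0$. Hence $e(t)$ decreases to one of the values $P_N$, and this $N$ is the one in (7.2) for all large $t$.

The gap $G=e-P_N\ge0$ satisfies $G\le C\omega(\varepsilon)$ for all large $t$; this is trivial when $\varepsilon(t)$ is not small. By (7.1), for almost every large $t$,
$$G'\le-\frac{cG}{\log(2+1/G)}\quad(n=2),\qquad G'\le-cG^{2-2/n}\quad(n\ge3).$$
Since $G$ is monotone, these inequalities can be integrated. They give $G\le Ce^{-c\sqrt t}$ for $n=2$, and $G\le Ct^{-n/(n-2)}$ for $n\ge3$.

Summing the second estimate in (7.1) over dyadic time intervals shows that $E(t)$ converges in $L^1$ to a set $E_\infty$, at the stated rates.

By (7.2) at the times $t_k$, the function $\chi_{E_\infty}$ is an $L^1$ limit of sums of $N$ indicator functions of balls of radius $r_N$. Their centres must stay bounded. So $\chi_{E_\infty}$ is itself such a sum, and the balls are disjoint. Since $P(E(t))\le e(t)\to P_N=P(E_\infty)$, lower semicontinuity gives convergence of the perimeters.

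Finally, suppose the limit balls have disjoint closures. Let $t$ be large, $\varepsilon(t)$ small and $\tau$ small. The centres given by Theorem A for $E_j$ are then close to those of $E_\infty$, so they are uniformly separated. Theorem A(d) gives $G\le C\varepsilon^2$, and hence $G'\le-cG$. Now (7.1) gives exponential convergence. ∎
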